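# The exact asymptotic spectral gap for almost every open partially expanding map

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the transfer operators $\mathcal L_\nu$ of an $\mathbb R$-extension of a one-dimensional open expanding map, with roof function $\tau$, potential $V$ and expansion rate $J$. For almost every smooth $\tau$, in the sense of prevalence, the logarithm of the spectral radius converges to $\frac12\mathrm{Pr}(2(V-J))$ as $\nu\to\infty$. This is the value conjectured by Faure and Weich. We also lower their bound for every minimally captive system, and show that minimal captivity alone does not imply the conjectured value.

## 1 Introduction

Faure and Weich [FW] considered the operators $\mathcal L_\nu u=e^{i\nu\tau+V}u\circ\phi^{-1}$, where $\phi^{-1}$ is an open expanding map. They studied the upper limit $\gamma_{\rm asympt}$ of the logarithm of the spectral radius as $\nu\to\infty$. Under minimal captivity and two numerical conditions, they proved
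$$\gamma_{\rm asympt}\le \tfrac12\mathrm{Pr}(2(V-J))+\tfrac14\langle J\rangle ,$$
where $\langle J\rangle>0$ is an averaged expansion rate. The second term is present because their diagonal approximation stops at twice the Ehrenfest time. They conjectured that generically this term can be removed and that equality then holds [FW, Appendix C.3]. They trace the conjecture to Dolgopyat and Pollicott [DP].

We prove the conjecture for this model, with "generic" understood in the measure-theoretic sense of prevalence. The map and the potential are arbitrary, and the upper limit is in fact a limit.

Section 2 describes the model. Section 3 states the results, compares them with earlier work and sketches the proof. Section 4 relates the spectrum to sums over periodic orbits. Section 5 establishes the diagonal approximation beyond every fixed multiple of the Ehrenfest time. Section 6 shows that the periodic orbit sums are very rarely small. Section 7 completes the proofs. Appendix A treats an exceptional system, and Appendix B contains the estimates on the pressure.

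## 2 The model

### 2.1 Iterated function system

We use the setting of [FW]. Let $I$ be a union of disjoint compact intervals $I_1,\dots,I_N$, with $N\ge2$. Let $i\rightsquigarrow j$ be a transition relation with primitive adjacency matrix. For $i\rightsquigarrow j$, let $\phi_{i,j}:I_i\to\mathrm{Int}\,I_j$ be smooth, with $0<|\phi_{i,j}'|\le\theta<1$. The images of these maps are assumed pairwise disjoint.

Let $\mathcal W_n$ be the set of admissible words $w=(w_0,\dots,w_n)$. Put
$$\phi_w=\phi_{w_{n-1},w_n}\circ\dots\circ\phi_{w_0,w_1},\qquad I_w=\phi_w(I_{w_0}),\qquad K_n=\bigsqcup_{w\in\mathcal W_n}I_w .$$
A word is *closed* if $w_0=w_n$. A *$k$-block* of a word is a subword of $k+1$ consecutive letters.

The inverses of the branches form an expanding map $\phi^{-1}:K_1\to I$, and we set $J=\log|(\phi^{-1})'|$. For a function $f$ on $K_1$, the Birkhoff sums and (for real $f$) the pressure are
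$$f_w(x)=\sum_{k=1}^nf\big(\phi_{(w_0,\dots,w_k)}(x)\big),\qquad \mathrm{Pr}(f)=\lim_{n\to\infty}\frac1n\log\sum_{w\in\mathcal W_n}\sup e^{f_w}.$$
We use the standard bounded distortion estimates: for $j\ge1$ and $w\in\mathcal W_n$,
$$|\phi_w^{(j)}|\le C_j\theta^n,\qquad |(f_w)^{(j)}|\le C_j\|f\|_{C^j}.\tag{2.1}$$

### 2.2 The transfer operator

Let $\tau\in C^\infty(K_1;\mathbb R)$, $V\in C^\infty(K_1;\mathbb C)$ and $\nu\ge1$. Set $\mathcal L_\nu u=e^{i\nu\tau+V}u\circ\phi^{-1}$ on $K_1$, and $\mathcal L_\nu u=0$ elsewhere. Fix a smooth function $\chi$ supported in some $K_a$ and positive in its interior, and put $\mathcal L_{\nu,\chi}=\chi^{-1}\mathcal L_\nu\chi$.

The space $H^s_\nu(\mathbb R)$ has the norm $\|(1+\xi^2)^{s/2}\hat f\|_{L^2}$, where
$$f(x)=(\nu/2\pi)^{1/2}\int e^{i\nu\xi x}\hat f(\xi)\,d\xi .$$
By [AFW] (see [FW, Section 2.4]), for every $r>0$ and all large $m$, the spectrum of $\mathcal L_{\nu,\chi}$ on $H_\nu^{-m}(\mathbb R)$ in $\{|z|>r\}$ is discrete and independent of $m$ and $\chi$. Its points are the *resonances*. Let $r_s(\nu)$ be their largest modulus, or $0$ if there are none, and put
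$$\gamma_{\rm asympt}=\limsup_{\nu\to\infty}\log r_s(\nu),\qquad \gamma_{\rm conj}(V)=\tfrac12\mathrm{Pr}\big(2(\mathrm{Re}\,V-J)\big).$$

### 2.3 Conditions on the roof function

Following [HSY], a set of roof functions is *prevalent* if it contains a Borel set $\mathcal G\subset C^\infty(K_1;\mathbb R)$ with the following property. There is a random function $\psi$ with compactly supported law such that, for **every** $\tau_0$, we have $\tau_0+\psi\in\mathcal G$ almost surely. Prevalent sets are dense and stable under countable intersections. In finite dimension they are exactly the sets of full Lebesgue measure.

The system is *minimally captive* [FW, Section 4.1] if the multivalued map
$$(x,\xi)\mapsto\big(\phi_{i,j}(x),\ \xi/\phi'_{i,j}(x)+\tau'(\phi_{i,j}(x))\big)$$
becomes single valued when restricted to a neighbourhood of its trapped set. This condition does not involve $V$. It is not assumed in Theorems 3.1 and 3.2.

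## 3 The main results

### 3.1 Theorems

**Theorem 3.1 ("Limit of the spectral radius").** *For every iterated function system and every potential $V$, there is a prevalent set of roof functions for which*
$$\lim_{\nu\to\infty}\log r_s(\nu)=\gamma_{\rm conj}(V).$$
*The limit is over all real $\nu$. In particular $\gamma_{\rm asympt}=\gamma_{\rm conj}(V)$.*

The upper bound holds for all potentials simultaneously, with control of the norms.

**Theorem 3.2 ("Bound of the powers and of the resolvent").** *There is a prevalent set of roof functions with the following property. For every $V$, every sufficiently large integer $m$ and every $\epsilon>0$, there is $\nu_\epsilon$ such that*
$$\|\mathcal L_{\nu,\chi}^n\|_{H^{-m}_\nu}\le\nu^{1/2+\epsilon}e^{n(\gamma_{\rm conj}(V)+\epsilon)}\qquad(\nu\ge\nu_\epsilon,\ n\ge0).$$
*The same estimate holds for all potentials in a neighbourhood of $V$. Consequently*
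$$\|(z-\mathcal L_{\nu,\chi})^{-1}\|_{H_\nu^{-m}}\le C_\epsilon\nu^{1/2+\epsilon}\qquad\big(\nu\ge\nu_\epsilon,\ |z|\ge e^{\gamma_{\rm conj}(V)+2\epsilon}\big).$$

The third theorem has no exceptional set.

**Theorem 3.3 ("Bound for every minimally captive system").** *Let $V$ be real and $D=V-\frac12J$. Under minimal captivity,*
$$\gamma_{\rm asympt}\le\inf_{p\ge1}\gamma_p,\qquad \gamma_p:=\frac1p\mathrm{Pr}\Big(pD-\frac12J\Big).$$

**Remark 3.4.** Minimal captivity cannot replace genericity in Theorem 3.1. Appendix A gives minimally captive systems with $\gamma_{\rm asympt}>\gamma_{\rm conj}$.

**Remark 3.5.** Prevalence differs from genericity in the sense of Baire. By continuity of the resonances, the set $\{\tau:\gamma_{\rm asympt}\ge\gamma_{\rm conj}\}$ is a $G_\delta$, so Theorem 3.1 shows that it is also residual. We do not know whether the opposite inequality holds on a residual set.

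**Earlier results on $\gamma_{\rm asympt}$** (for real $V$).

- One always has $\gamma_{\rm asympt}\le\gamma_{\rm Gibbs}:=\mathrm{Pr}(V-J)$, which equals $\gamma_1$. Dolgopyat's method [Dol] makes this inequality strict under a non-integrability condition.
- Under minimal captivity, [AFW] gives $\gamma_{\rm asympt}\le\gamma_{\rm sc}$, the largest asymptotic Birkhoff average of $D$. This number is $\lim_{p\to\infty}\gamma_p$.
- Put $u(t)=\mathrm{Pr}(2(V-J)+tJ)$. Define $\beta$ by $u(\beta)=2\gamma_{\rm Gibbs}$, and let $\langle J\rangle=(u(\beta)-u(0))/\beta$. The main theorem of [FW] gives $\gamma_{\rm asympt}\le\gamma_{\rm up}:=\gamma_{\rm conj}+\frac14\langle J\rangle$ under minimal captivity, provided that $\beta\ge\frac12$ and that $\langle J\rangle$ is less than twice the minimal expansion rate. For $\beta\ge\frac12$, convexity of $u$ gives
$$\gamma_2=\tfrac12u(\tfrac12)\le\tfrac12u(0)+\tfrac14\langle J\rangle=\gamma_{\rm up}.$$
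This is strict if $\beta>\frac12$ and $J$ is not cohomologous to a constant. So Theorem 3.3 lowers the bound of [FW] and removes the condition on $\langle J\rangle$.

**Related models.** Tsujii [Tsu] obtained explicit gaps for generic suspensions of $x\mapsto kx \bmod 1$, using prevalence. For convex co-compact hyperbolic surfaces, the counterpart of $\gamma_{\rm conj}$ was conjectured in [JN]. The gaps proved in [BD] and [CD] do not reach it, and Theorem 3.1 says nothing about those particular roof functions. Moy [Moy] treats random covers in the limit of large degree. Gap criteria for damped waves that combine damping and entropy, as Theorem 3.3 does, are discussed in [Non].

Two works on random roof functions are closest to our method. For analytic extensions of Anosov maps, Naud [Nau] used traces to obtain the lower bound $\gamma_{\rm conj}-\epsilon$ at some nonzero frequency, with positive probability. For expanding circle maps, Gossart [Gos] proved a central limit theorem for traces up to time $c\log\nu$, where $c$ tends to $0$ as the regularity grows. We borrow the use of traces from the first, and the splitting of the roof function into independent scales from the second.

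### 3.2 A consequence for suspension semiflows

Let $\tau>0$ and let $V$ be real. Call $s\in\mathbb C$ a resonance of the suspension if $1$ is a resonance of $u\mapsto e^{V-s\tau}u\circ\phi^{-1}$. Define $s_0$ by $\mathrm{Pr}(2(V-J-s_0\tau))=0$. For $V=J$, the number $s_0$ is half the topological entropy of the semiflow.

**Corollary 3.6.** *If $\tau>0$ lies in the prevalent set of Theorem 3.2, then for every $\epsilon>0$ the resonances of the suspension with $\mathrm{Re}\,s\ge s_0+\epsilon$ form a bounded set.*

*Proof.* The Gibbs bound (Lemma 4.2(c)) excludes large $\mathrm{Re}\,s$. For $\sigma$ in a compact subset of $(s_0,\infty)$, the potentials $V-\sigma\tau$ form a compact set on which $\gamma_{\rm conj}<0$. Cover it by finitely many of the neighbourhoods in Theorem 3.2. Complex conjugation handles the other sign of $\mathrm{Im}\,s$. ∎

### 3.3 Sketch of the proof

A random smooth perturbation of $\tau$ attaches an independent, almost uniform phase to each word of length $\ell$, provided $\ell$ is somewhat smaller than $\log\nu$. Two orbits of length $n$ are then correlated only if they contain the same $\ell$-blocks. An orbit can be reassembled from about $n/\ell$ of its blocks, so it has at most about $n^{n/\ell}$ partners. This number is $\nu^{o(1)}$ even for some times $n\gg\log\nu$. Sums over orbits therefore have square root cancellation at times when powers of $\nu$ are negligible, which gives the upper bound.

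For the lower bound, we view a sum over periodic orbits as a map from the torus of phases to $\mathbb C$. Its differential has rank two with overwhelming probability. The sum is therefore small so rarely that a union bound over all frequencies succeeds.

## 4 Finite rank approximation and periodic orbits

This section is deterministic. Fix $V_*$ and consider potentials with $\sup|\mathrm{Re}\,V|\le V_*$. Put
$$\Lambda=Ne^{V_*},\qquad\rho=N^{-1}e^{-V_*-\sup J-1},$$
and fix an integer $m$ such that
$$\Lambda\theta^{m/2}<\rho.\tag{4.1}$$
Note that $N\rho\le e^{\gamma_{\rm conj}(V)-1}$. Constants $C,c>0$ may depend on the iterated function system, on $\chi$, $m$ and $V_*$, and on bounds for the $C^{m+2}$ norms of $V$ and $\tau$. They never depend on $\nu$, $n$, or the parameter $L$ introduced below.

### 4.1 The dual operator

Let $g=V-J$. Define an operator $M$ on functions on $I$ by
$$M^nf(x)=\sum_{w\in\mathcal W_n,\ w_0=i}e^{g_w(x)+i\nu\tau_w(x)}f(\phi_w(x)),\qquad x\in I_i .$$
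If $\tilde\chi\in C_0^\infty(\mathbb R)$ equals $1/\chi$ near $K_{a+1}$, a change of variables gives
$${}^t\mathcal L_{\nu,\chi}^n=\chi M^n\tilde\chi\qquad(n\ge1).\tag{4.2}$$
For a finite union of intervals $E$, put $\|f\|^2_{H^m_\nu(E)}=\sum_{j\le m}\|\nu^{-j}f^{(j)}\|_{L^2(E)}^2$.

**Lemma 4.1.** *For $f\in H^m(K_n)$,*
$$\|M^nf\|_{H^m_\nu(I)}\le C\Lambda^n\sum_{j=0}^m(\theta^n/\nu)^j\|f^{(j)}\|_{L^2(K_n)}.$$

*Proof.* Apply $\nu^{-k}\partial_x^k$, with $k\le m$, to the term indexed by $w$. By (2.1), the coefficient of $f^{(j)}\circ\phi_w$ is at most $C|e^{g_w}|(\theta^n/\nu)^j$. Change variables in the $L^2$ norm, use $|e^{g_w}||\phi_w'|^{-1/2}\le e^{nV_*}$, and sum over the at most $N^{n+1}$ words. ∎

Choose points $x_w\in I_w$, taking the fixed point of $\phi_w$ when $w$ is closed. Let $\Pi_nf$ be equal, on each $I_w$ with $w\in\mathcal W_n$, to the Taylor polynomial of $f$ of degree $m-1$ at $x_w$. The operator $B_n=M^n\Pi_n$ on $H^m_\nu(I)$ has rank at most $mN^{n+1}$.

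**Lemma 4.2.**

*(a) We have $\|M^n-B_n\|\le C\nu^m(\Lambda\theta^m)^n$.*

*(b) With $\kappa_w=\sum_{j<m}\phi_w'(x_w)^j$, the trace of $B_n$ is*
$$F_n(\nu):=\sum_{w\in\mathcal W_n\ \rm closed}\kappa_w\,e^{g_w(x_w)+i\nu\tau_w(x_w)}.$$

*(c) The spectrum of $\mathcal L_{\nu,\chi}$ on $H_\nu^{-m}$ in $\{|z|\ge\rho\}$ consists of the resonances in that region. The spectral radius of $M$ on $H^m(I)$ is at most $\max(r_s(\nu),\rho)$. Also $r_s(\nu)\le e^{\mathrm{Pr}(\mathrm{Re}\,g)}$.*

*Proof.* Taylor's formula gives
$$\|(f-\Pi_nf)^{(j)}\|_{L^2(K_n)}\le C\theta^{n(m-j)}\|f^{(m)}\|_{L^2(I)}.$$
So (a) follows from Lemma 4.1.

The operator $B_n$ is the sum over $w$ and $j<m$ of the rank one operators
$$f\mapsto \frac{f^{(j)}(x_w)}{j!}\,1_{I_{w_0}}e^{g_w+i\nu\tau_w}(\phi_w-x_w)^j .$$
Such an operator has trace zero if $w$ is not closed. Otherwise its trace is $\phi_w'(x_w)^je^{g_w(x_w)+i\nu\tau_w(x_w)}$. This proves (b).

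By (a) and (4.2), both $M$ and $\mathcal L_{\nu,\chi}$ have essential spectral radius at most $\Lambda\theta^m<\rho$. Sobolev spaces are densely nested, so the spectrum outside this radius does not change when $m$ increases [BT, Lemma A.1]. This gives the first assertion of (c).

If $Mf=\lambda f$ with $\lambda\ne0$ and $f\neq0$, then ${}^t\mathcal L_{\nu,\chi}(\chi f)=\lambda\chi f$. Moreover $\chi f\ne0$, because $f=\lambda^{-a}M^af$ is determined by its values on $K_a$. This gives the second assertion. For the third, apply (4.2) to an eigenfunction of ${}^t\mathcal L_{\nu,\chi}$, take supremum norms and let $n\to\infty$. ∎

### 4.2 Traces and the spectral radius

We divide the large frequencies into the ranges
$$\mathcal N_L=\big[\theta^{-(L-1)^7/2},\ \theta^{-L^7/2}\big],\qquad L\in\mathbb N.$$
Thus $\log\nu\asymp L^7$ on $\mathcal N_L$. All statements involving $L$ are meant for large $L$.

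**Proposition 4.3.** *For $\nu\in\mathcal N_L$ and $n=L^8$,*
$$|F_n(\nu)|\le e^{CL^7}\max(r_s(\nu),N\rho)^n .$$

*Proof.* By Lemma 4.2(a) and (4.1), $\|M^k-B_k\|\le\rho^k$ for all $k\ge L^7$. Put
$$T=M^{L^7},\qquad B=B_{L^7},\qquad R=T-B,\qquad s=\max(r_s(\nu),\rho)^{L^7}.$$
Both $\|R\|$ and the spectral radius of $T$ are at most $s$. Hence the determinant
$$\Delta(\zeta)=\det\big(1-\zeta(1-\zeta R)^{-1}B\big)=\det\big((1-\zeta R)^{-1}(1-\zeta T)\big)$$
is holomorphic and has no zeros for $|\zeta|\le1/(2s)$. Since $\|B\|\le e^{CL^7}$, on this disc
$$\log|\Delta|\le\mathrm{rank}(B)\log(1+\|B\|/s)\le e^{CL^7}.$$
The logarithmic derivative of a perturbation determinant [GK, Chapter IV] gives
$$\log\Delta(\zeta)=-\sum_{k\ge1}\frac{\zeta^k}{k}\mathrm{Tr}(T^k-R^k).$$
If a holomorphic function vanishes at $0$ and has real part at most $A$ on a disc of radius $r$, then its $k$-th Taylor coefficient is at most $2Ar^{-k}$ in modulus (Carathéodory's inequality). Therefore
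$$|\mathrm{Tr}(T^L-R^L)|\le 2L\,e^{CL^7}(2s)^L .$$
Finally, $B_n-(T^L-R^L)=(B_n-M^n)+R^L$ has norm at most $2\rho^n$. Its rank is at most $\mathrm{rank}\,B_n+L\,\mathrm{rank}\,B\le CN^n$. So its trace is at most $C(N\rho)^n$ in modulus. ∎

## 5 Diagonal approximation

### 5.1 The random roof function

Distinct intervals $I_u$, $u\in\mathcal W_k$, are at distance at least $e^{-Ck}$. This follows from the disjointness of the images of the branches and the lower bound on $|\phi'_{i,j}|$. Choose smooth functions $\psi_u$ that equal $1$ on $I_u$, vanish on the rest of $K_k$, and satisfy $\|\psi_u\|_{C^r}\le C_re^{Crk}$.

Fix an arbitrary $\tau_0$ and put
$$\tau=\tau_0+\sum_{k\ge1}k^{-k}\sum_{u\in\mathcal W_k}t_u\psi_u,\tag{5.1}$$
where the $t_u$ are independent and uniform in $[-1,1]$. The series converges in every $C^r$ norm, uniformly in $(t_u)$. So its law has compact support in $C^\infty$.

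For frequencies in $\mathcal N_L$ we use the parameters
$$h=L^6,\qquad\ell=2h,\qquad q=L^9,\qquad\Theta=L^{5L^2}.$$
Fix $\nu\in\mathcal N_L$ and condition on all $t_u$ with $u\notin\mathcal W_\ell$. Let $\tau^\flat$ be (5.1) without the term $k=\ell$, and put
$$z_u=\exp(i\nu\ell^{-\ell}t_u),\qquad u\in\mathcal W_\ell .$$
Each $z_u$ has density at most $1+\pi\ell^\ell/\nu\le1+e^{-cL^7}$ with respect to Haar measure on the circle, and $\#\mathcal W_\ell\le e^{CL^6}$. Consequently:
$$\text{the law of }z=(z_u)\text{ has density at most }2\text{ with respect to Haar measure.}\tag{5.2}$$
Below, $\|\cdot\|_p$ is the $L^p$ norm for Haar measure. By Markov's inequality, $|X|\le e\|X\|_{2q}$ outside a set of Haar measure at most $e^{-2q}$.

For $y\in\mathcal W_{n+\ell-1}$, let $z^y$ be the product of $z_u$ over the $n$ successive $\ell$-blocks $u$ of $y$. Suppose that $v\in\mathcal W_{\ell-1}$ and that $w\in\mathcal W_n$ starts with the last letter of $v$. Their concatenation $vw$ lies in $\mathcal W_{n+\ell-1}$. For $x\in I_v$, the point $\phi_{(w_0,\dots,w_k)}(x)$ lies in $I_u$, where $u$ is the $k$-th $\ell$-block of $vw$. Hence
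$$e^{i\nu\tau_w(x)}=e^{i\nu\tau^\flat_w(x)}\,z^{vw}\qquad(x\in I_v).\tag{5.3}$$
This applies in particular to $x=x_w$ for a closed word $w$, with $vw$ the periodic extension of $w$ to the left.

### 5.2 Counting correlated orbits

**Lemma 5.1 ("Diagonal approximation").** *For $1\le n\le L^8$ and any complex numbers $a_y$, $y\in\mathcal W_{n+\ell-1}$,*
$$\Big\|\sum_ya_yz^y\Big\|_{2q}\le\Theta\Big(\sum_y|a_y|^2\Big)^{1/2}.$$

*Proof.* A word $y$ is determined by its $\ell$-blocks at the positions $0,\ell,2\ell,\dots$ together with its last $\ell$-block. These are at most $n/\ell+2$ blocks. A monomial $z^{y_1}\cdots z^{y_q}$ involves at most $qn$ variables. It therefore comes from at most
$$(qn)^{q(n/\ell+2)}\le L^{17q(L^2/2+2)}\le\Theta^{2q}$$
tuples $(y_1,\dots,y_q)$. Parseval's identity and the Cauchy–Schwarz inequality give
$$\Big\|\Big(\sum_ya_yz^y\Big)^q\Big\|_2^2\le\Theta^{2q}\Big(\sum_y|a_y|^2\Big)^q.\qquad∎$$

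The next lemma lets us treat a whole ball of potentials with one random variable.

**Lemma 5.2.** *Given $m$ and $\eta>0$, there are $\delta,\omega>0$ and numbers $\bar c_p\ge0$, $p\in\mathbb Z$, with $\sum_p\bar c_p(1+|p|)^m\le e^\eta$ and the following property. If $\|U\|_{C^{m+2}(K_1)}\le2\delta$, then $e^{U(x)}=\sum_pc_pe^{i\omega px}$ on $K_1$, with $|c_p|\le\bar c_p$.*

*Proof.* Extend $e^U-1$ to a function of a fixed large period $2\pi/\omega$, with $C^{m+2}$ norm at most $C\delta$. Take $\bar c_p=1_{p=0}+C'\delta(1+|p|)^{-m-2}$ with $\delta$ small. ∎

For $\mathbf p\in\mathbb Z^n$, put $\bar c_{\mathbf p}=\prod_k\bar c_{p_k}$ and $\langle\mathbf p\rangle=\prod_k(1+|p_k|)$. For such $U$ and $w\in\mathcal W_n$ we obtain
$$e^{U_w}=\sum_{\mathbf p}c_{\mathbf p}E_{\mathbf p,w},\qquad E_{\mathbf p,w}=\exp\Big(i\omega\sum_{k=1}^np_k\phi_{(w_0,\dots,w_k)}\Big).\tag{5.4}$$
The coefficients $c_{\mathbf p}$ do not depend on $w$. Using (2.1) for the last bound, we have
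$$|c_{\mathbf p}|\le\bar c_{\mathbf p},\qquad\sum_{\mathbf p}\bar c_{\mathbf p}\langle\mathbf p\rangle^m\le e^{\eta n},\qquad\|E_{\mathbf p,w}\|_{C^m}\le C\langle\mathbf p\rangle^m.\tag{5.5}$$

### 5.3 Almost sure upper bounds

**Proposition 5.3.** *Fix $\eta>0$ and $V_0$ with $\sup|\mathrm{Re}\,V_0|\le V_*$. Let $\delta$ be as in Lemma 5.2 and $\gamma=\gamma_{\rm conj}(V_0)$. Almost surely, the following hold for all large $L$ and all $\nu\in\mathcal N_L$.*

*(a) For all $V$ with $\|V-V_0\|_{C^{m+2}}\le\delta$ and $\sup|\mathrm{Re}\,V|\le V_*$, and all $n\ge0$,*
$$\|\mathcal L^n_{\nu,\chi}\|_{H_\nu^{-m}}\le\nu^{1/2+\eta}e^{n(\gamma+2\eta)}.$$

*(b) For $V=V_0$ and $n=L^8$, we have $|F_n'(\nu)|\le e^{n(\gamma+2\eta)}$.*

*Proof.* Choose a $1/L$-dense set of at most $e^{CL^7}$ frequencies $\nu_0\in\mathcal N_L$. If $|\nu-\nu_0|\le2/L$, the weight with parameters $(\nu,V)$ equals the weight with parameters $(\nu_0,V_0+U)$, where
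$$U=V-V_0+i(\nu-\nu_0)\tau .$$
Since $\tau$ stays in a compact set, $\|U\|_{C^{m+2}}\le2\delta$ for large $L$. For real $\nu$, the Sobolev norms with parameters $\nu$ and $\nu_0$ are uniformly equivalent. We apply Section 5.1 at the frequency $\nu_0$.

(a) Let $1\le n\le L^8$ and $|\xi|\le\theta^{-n}$. For $x\in K_{\ell-1}$ put
$$G_{\mathbf p,\xi}(x)=\sum_{w\in\mathcal W_n,\ x\in I_{w_0}}E_{\mathbf p,w}(x)\exp\big((V_0-J)_w(x)+i\nu_0\tau_w(x)+i\nu_0\xi\phi_w(x)\big).$$
Let $j\le m$, $v\in\mathcal W_{\ell-1}$ and $x\in I_v$. By (5.3), $\nu_0^{-j}G^{(j)}_{\mathbf p,\xi}(x)=\sum_wa_wz^{vw}$, where the $a_w$ do not depend on $z$. By (2.1), (5.5) and (B.1),
$$|a_w|\le C\langle\mathbf p\rangle^m|e^{(V_0-J)_w(x)}|,\qquad\sum_w|a_w|^2\le C\langle\mathbf p\rangle^{2m}e^{2n\gamma}.$$
Define
$$X=\sum_{\mathbf p}\bar c_{\mathbf p}\Big(\int_{|\xi|\le\theta^{-n}}\|G_{\mathbf p,\xi}\|^2_{H^m_{\nu_0}(K_{\ell-1})}\frac{d\xi}{1+\xi^2}\Big)^{1/2}.$$
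Lemma 5.1 and Minkowski's inequality give $\|X\|_{2q}\le C\Theta e^{n(\gamma+\eta)}$. There are at most $e^{CL^7}$ pairs $(\nu_0,n)$, and $\sum_Le^{CL^7-2L^9}<\infty$. By (5.2) and the Borel–Cantelli lemma, almost surely
$$X\le C\Theta e^{n(\gamma+\eta)}$$
for all large $L$ and all these pairs.

Let $f$ have norm $1$ in $H^m_{\nu_0}(\mathbb R)$. Write $f=f_0+f_1$, where $\hat f_0$ is the restriction of $\hat f$ to $|\xi|\le\theta^{-n}$. Fourier inversion, (5.4) and the Cauchy–Schwarz inequality give
$$\|M^nf_0\|_{H^m_{\nu_0}(K_{\ell-1})}\le C\nu_0^{1/2}X .$$
Since $\|\nu_0^{-j}f_1^{(j)}\|_{L^2}\le\theta^{n(m-j)}$, Lemma 4.1 gives
$$\|M^nf_1\|_{H^m_{\nu_0}(I)}\le C(\Lambda\theta^m)^n\le Ce^{n\gamma}.$$
By the same lemma, $M^{\ell-1}:H^m_{\nu_0}(K_{\ell-1})\to H^m_{\nu_0}(I)$ has norm at most $e^{CL^6}$. Together with (4.2), this yields
$$\|\mathcal L_{\nu,\chi}^k\|_{H^{-m}_\nu}\le e^{CL^6}\nu^{1/2}e^{k(\gamma+\eta)}\le\nu^{1/2+\eta}e^{k(\gamma+\eta)}$$
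for $\ell\le k\le L^8$. For $k<\ell$ the same bound follows directly from Lemma 4.1. For $k=L^8$ the right side is at most $e^{k(\gamma+2\eta)}$. Submultiplicativity now gives (a) for all times.

(b) The function $F_n$ is entire in $\nu$. For complex $\nu$ with $|\nu-\nu_0|\le2/L$, (5.4) gives
$$|F_n(\nu)|\le\sum_{\mathbf p}\bar c_{\mathbf p}\Big|\sum_{w\ \rm closed}\kappa_wE_{\mathbf p,w}(x_w)e^{g_w(x_w)+i\nu_0\tau_w(x_w)}\Big|.$$
By (5.3) and Lemma 5.1, the right side has $L^{2q}$ norm at most $C\Theta e^{n(\gamma+\eta)}$. Apply the Borel–Cantelli lemma as above, then Cauchy's estimate on discs of radius $1/L$. ∎

## 6 Small values of the periodic orbit sums

In this section $n=L^8$ and $\gamma=\gamma_{\rm conj}(V)$.

**Proposition 6.1.** *For every $\nu\in\mathcal N_L$ and $s>0$,*
$$\mathbb P\big(|F_n(\nu)|\le se^{n\gamma}\big)\le e^{CL^6}s^2+6e^{-2q}.$$

The rest of the section proves this. We condition as in Section 5.1.

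An *orbit* $o$ is a closed word in $\mathcal W_n$ up to cyclic rotation. Its blocks are read cyclically, at $n$ positions. Let $z^o$ be the product of $z_u$ over its $n$ $\ell$-blocks. The terms of $F_n$ are invariant under rotation, and $\frac12\le\kappa_w\le2$. By (5.3) and (B.1), we can therefore write
$$F_n(\nu)=\Sigma\,P(z),\qquad P(z)=\sum_oa_oz^o,\qquad\sum_o|a_o|^2=1,\qquad\Sigma\ge ce^{n\gamma}.\tag{6.1}$$
Here $\Sigma$ and the $|a_o|$ are deterministic. Also $|a_o|^2\le Cn^2\mu(w)$ for every representative $w$ of $o$, with $\mu$ as in Appendix B.

Call an orbit *simple* if its $n$ $h$-blocks are distinct. Say that two orbits *meet* if they have an $h$-block in common. Lemma B.1 gives
$$\sum_{o\ \rm not\ simple}|a_o|^2\le e^{-cL^6},\qquad\sum_{o,o'\ \rm meet}|a_o|^2|a_{o'}|^2\le e^{-cL^6}.\tag{6.2}$$

### 6.1 Markers and separation of orbits

The degree of $P$ is too large for hypercontractivity to be useful. We lower it by freezing all variables outside a sparse set $S\subset\mathcal W_\ell$. As in symbolic dynamics, we call the elements of $S$ *markers*.

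Let $S(o)$ be the set of markers occurring in $o$, and put $d=2L^5$. Call $o$ *good* if:

1. it is simple;
2. among any $h$ consecutive positions, at least one is the start of a marker;
3. $\#S(o)\le d$.

Choose $S$ at random, including each word independently with probability $L^{-3}$. A simple orbit has distinct $\ell$-blocks. So it violates condition 2 with probability at most $ne^{-L^3}$. It contains $L^5$ markers on average, so by Chernoff's inequality it violates condition 3 with probability at most $e^{-L^5/3}$. By (6.2) we can fix a deterministic $S$ such that
$$\sum_{o\ \rm not\ good}|a_o|^2\le e^{-L^3/2}.\tag{6.3}$$
A good orbit has at least $n/h=L^2$ markers, and they cover it. Two consecutive markers overlap in an $h$-block, because $\ell=2h$.

**Lemma 6.2 ("Separation of orbits").** *Let $o,o',o''$ be good orbits with $o\ne o'$. If $S(o)\cap S(o')\ne\emptyset$ and $S(o)\subset S(o')\cup S(o'')$, then $o'$ and $o''$ meet.*

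*Proof.* Suppose that they do not meet. Then two consecutive markers of $o$ cannot lie one in $o'$ and the other in $o''$. Hence all markers of $o$ occur in $o'$, each at a unique position.

Two consecutive markers of $o$ share an $h$-block, and this block occurs only once in $o'$. So the difference between the position in $o'$ and the position in $o$ is the same for both markers, and hence for all markers. Since the markers cover $o$, we get $o=o'$, a contradiction. ∎

### 6.2 The differential has rank two

Write $z_u=e^{i\vartheta_u}$ and $\partial_u=z_u\,\partial/\partial z_u$. Then $\partial P/\partial\vartheta_u=i\partial_uP$.

**Lemma 6.3.** *Outside a set of Haar measure at most $3e^{-2q}$, both singular values of the real differential of $\vartheta\mapsto P\in\mathbb R^2$ are at least $1$.*

*Proof.* Write $P=P_1+P_2$, where $P_1$ is the sum over good orbits.

*The remainder.* The operator $\partial_u$ multiplies $z^o$ by the number of occurrences of $u$ in $o$, and these numbers add up to $n$. By Lemma 5.1, Minkowski's inequality and (6.3),
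$$\Big\|\Big(\sum_u|\partial_uP_2|^2\Big)^{1/2}\Big\|_{2q}\le\Theta\,n\,e^{-L^3/4}\le e^{-1}.\tag{6.4}$$

*The main part.* Freeze the $z_u$ with $u\notin S$ and absorb them into the coefficients. This does not change $|a_o|$. Now $P_1=\sum_{o\ \rm good}a_oz^{S(o)}$, where $z^{S(o)}=\prod_{u\in S(o)}z_u$. Define $Y_1$ and $Y_2$ by
$$\sum_{u\in S}|\partial_uP_1|^2=\sum_{o\ \rm good}\#S(o)\,|a_o|^2+Y_1,\qquad \sum_{u\in S}(\partial_uP_1)^2=Y_2 .$$
The diagonal sum in the first formula is at least $L^2/2$. With $k(o,o')=\#(S(o)\cap S(o'))\le d$ and sums over good orbits,
$$Y_1=\sum_{o_1\ne o_2}k(o_1,o_2)\,a_{o_1}\overline{a_{o_2}}\,z^{S(o_1)}\bar z^{S(o_2)},\qquad Y_2=\sum_{o_1,o_2}k(o_1,o_2)\,a_{o_1}a_{o_2}\,z^{S(o_1)}z^{S(o_2)}.$$

Let $\mathcal P$ be the set of ordered pairs of good orbits that meet. Declare two pairs equivalent if they have the same multiset $S(o)+S(o')$. We claim that, for $j=1,2$,
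$$\|Y_j\|_2^2\le d^2\sum_{\substack{(o,o'),(\tilde o,\tilde o')\in\mathcal P\\ \rm equivalent}}|a_oa_{o'}a_{\tilde o}a_{\tilde o'}|,\tag{6.5}$$
where the norm is taken in the marker variables.

For $Y_2$ this is immediate, since orbits with a common marker meet. For $Y_1$, two nonzero terms indexed by $(o_1,o_2)$ and $(o_3,o_4)$ are orthogonal unless
$$S(o_1)+S(o_4)=S(o_2)+S(o_3).$$
In that case Lemma 6.2, applied to $(o_2,o_1,o_4)$, shows that $o_1$ and $o_4$ meet. Applied to $(o_1,o_2,o_3)$, it shows that $o_2$ and $o_3$ meet. This proves (6.5).

A good orbit is determined by its at most $d$ markers and their positions. So an equivalence class has at most $(2dn+1)^{2d}$ elements. By the Cauchy–Schwarz inequality and (6.2),
$$\|Y_j\|_2^2\le d^2(2dn+1)^{2d}e^{-cL^6}\le e^{CL^5\log L-cL^6}.$$

Weissler's theorem [Wei] states that the Fourier multiplier $r^{|k|}$ on the circle is a contraction from $L^2$ to $L^p$ when $p\ge2$ and $r=(p-1)^{-1/2}$. By tensorization, a trigonometric polynomial $Y$ whose frequencies $\alpha$ satisfy $\sum_u|\alpha_u|\le2d$ obeys $\|Y\|_{2q}\le(2q)^d\|Y\|_2$. Since $(2q)^d\le e^{CL^5\log L}$, we obtain
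$$\|Y_1\|_{2q},\ \|Y_2\|_{2q}\le e^{-1},\tag{6.6}$$
uniformly in the frozen variables.

*Conclusion.* By (6.4) and (6.6), outside a set of measure at most $3e^{-2q}$ we have $|Y_1|\le1$, $|Y_2|\le1$ and $\sum_u|\partial_uP_2|^2\le1$. For every $\zeta\in\mathbb C$ with $|\zeta|=1$, it follows that
$$\sum_{u\in S}\big(\mathrm{Re}(i\zeta\partial_uP_1)\big)^2\ge\frac12\sum_{u\in S}|\partial_uP_1|^2-\frac12|Y_2|\ge\frac{L^2}4-1\ge4 .$$
By the triangle inequality, $|\nabla_\vartheta\mathrm{Re}(\zeta P)|\ge1$ for all such $\zeta$. This is the assertion. ∎

### 6.3 Proof of Proposition 6.1

Let $Q=\#\mathcal W_\ell\le e^{CL^6}$. Where both singular values are at least $1$, the Cauchy–Binet formula gives a pair $u,u'$ for which the Jacobian of $P$ in $(\vartheta_u,\vartheta_{u'})$ has modulus at least $1/Q$.

Fix such a pair and all the other variables. An equation $P=\text{const}$ consists of two real equations of degree at most $n$ in the sines and cosines of the two angles, together with two quadratic constraints. By Bézout's theorem, it has at most $4n^2$ solutions with nonzero Jacobian. By the area formula, the set of angles where $|P|\le r$ and the Jacobian has modulus at least $1/Q$ has area at most $4n^2Q\pi r^2$.

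Integrating over the other variables and summing over the pairs gives
$$\mathrm{Haar}(|P|\le r)\le Cn^2Q^3r^2+3e^{-2q}.$$
The proposition follows from (5.2) and (6.1). ∎

## 7 Proof of the main theorems

The operator $\mathcal L_{\nu,\chi}$ depends continuously in norm on $(\nu,\tau,V)$. Its spectrum in $\{|z|\ge\rho\}$ is discrete, so $\max(r_s,\rho)$ is continuous too. The sets of roof functions considered below are therefore Borel. Since $\tau_0$ in (5.1) is arbitrary, almost sure statements imply prevalence.

### 7.1 Proof of Theorem 3.2

Apply Proposition 5.3(a) to all integers $V_*$, all $m$ satisfying (4.1), all rational $\eta>0$, and all admissible $V_0$ in a countable dense set of potentials. This defines a prevalent set.

Given $V$, take $V_*>\sup|\mathrm{Re}\,V|$, any $m$ satisfying (4.1), and a rational $\eta<\epsilon/3$. The number $\delta$ depends only on $m$ and $\eta$. So we can choose an admissible $V_0$ in the dense set with $\|V-V_0\|_{C^{m+2}}<\min(\delta,\eta)$. Then $\gamma_{\rm conj}(V_0)\le\gamma_{\rm conj}(V)+\eta$, and the bound on the powers follows in a neighbourhood of $V$. The Neumann series gives the resolvent bound. ∎

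### 7.2 Proof of Theorem 3.1

Let $\gamma=\gamma_{\rm conj}(V)$. Theorem 3.2 gives $\limsup\log r_s(\nu)\le\gamma$.

For the lower bound, fix $0<\eta<1/8$ and let $n=L^8$. Choose an $e^{-6\eta n}$-dense subset of $\mathcal N_L$ with at most $e^{CL^7+6\eta n}$ points. By Proposition 6.1, the probability that $|F_n|\le2e^{n(\gamma-4\eta)}$ at one of these points is at most
$$e^{CL^7+6\eta L^8}\big(e^{-8\eta L^8}+e^{-2L^9}\big).$$
This is summable in $L$. By Proposition 5.3(b), almost surely for large $L$, the function $F_n$ varies by at most $e^{n(\gamma-4\eta)}$ between any point of $\mathcal N_L$ and the nearest chosen point. So almost surely, for all large $L$,
$$|F_n(\nu)|\ge e^{n(\gamma-4\eta)}\qquad\text{for all }\nu\in\mathcal N_L .$$
Proposition 4.3 then gives
$$\log\max(r_s(\nu),N\rho)\ge\gamma-4\eta-C/L .$$
Since $\log(N\rho)\le\gamma-1$, we conclude that $\liminf\log r_s(\nu)\ge\gamma-4\eta$. Let $\eta\to0$ along a sequence. ∎

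### 7.3 Proof of Theorem 3.3

We use the spectral gap theorem of [AFW], where complex potentials are allowed. It states that, under minimal captivity, $\gamma_{\rm asympt}$ is at most the largest asymptotic Birkhoff average of $\mathrm{Re}\,V-\frac12J$. In particular, $\gamma_{\rm asympt}\le0$ whenever $\mathrm{Re}\,V=\frac12J$.

The case $p=1$ is Lemma 4.2(c). Fix $p>1$. On the strip $0\le\mathrm{Re}\,\zeta\le p$, consider the potentials $V_\zeta=\frac12J+\zeta D$, so that $V_1=V$. Choose $V_*$ bounding all $|\mathrm{Re}\,V_\zeta|$, and let
$$f_\nu(\zeta)=\log\max(r_s(\nu;V_\zeta),\rho).$$
The logarithm of the spectral radius of a holomorphic family of bounded operators is subharmonic [Ves]. By Lemma 4.2(c), $f_\nu$ is therefore subharmonic. It is also continuous and bounded on the closed strip, with a bound independent of $\nu$.

On the two boundary lines we have:

- $f_\nu(\zeta)\le\mathrm{Pr}(pD-\frac12J)$ for $\mathrm{Re}\,\zeta=p$, by Lemma 4.2(c);
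- $\limsup_\nu f_\nu(\zeta)\le0$ for each $\zeta$ with $\mathrm{Re}\,\zeta=0$, by [AFW].

Bound $f_\nu(1)$ by the integral of $f_\nu$ against the harmonic measure of the strip at $\zeta=1$. This measure gives mass $1/p$ to the line $\mathrm{Re}\,\zeta=p$. Fatou's lemma, applied along any sequence $\nu\to\infty$, yields
$$\gamma_{\rm asympt}\le\limsup_{\nu\to\infty}f_\nu(1)\le\frac1p\mathrm{Pr}\Big(pD-\frac12J\Big).\qquad∎$$

## Appendix A. An exceptional example

Let $b\ge100$ be an integer. Take $I_1=[1/b,2/b]$ and $I_2=[3/b,4/b]$, allow all transitions, and put
$$\phi_{i,1}(x)=\frac{1+x}b,\qquad\phi_{i,2}(x)=\frac{3+x}b,\qquad\tau|_{I_1}=0,\qquad\tau|_{I_2}(x)=x,\qquad V=0 .$$
This is one of the linear systems shown to be minimally captive in [FW, Appendix A.1]. Here $\gamma_{\rm conj}=\log(\sqrt2/b)$ and $\gamma_{\rm Gibbs}=\log(2/b)$.

**Proposition A.1.** *With $\alpha=16\pi/b$,*
$$\gamma_{\rm asympt}\ge\log\frac{1+e^{-\alpha}\cos\alpha}{b}>\log\frac{3}{2b}>\gamma_{\rm conj}.$$
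*In particular $\gamma_{\rm Gibbs}-\gamma_{\rm asympt}\to0$ as $b\to\infty$.*

*Proof.* Let $x_*=1/(b-1)$, the fixed point of $\phi_{1,1}$. For a word $w$ with $w_0=1$, put $\sigma_k=w_k-1\in\{0,1\}$. Then
$$\tau_w(x_*)=\sum_{k=1}^n\sigma_k\Big(x_*+2\sum_{j=1}^k\sigma_jb^{j-k-1}\Big).$$
Take $\nu=2\pi(b-1)b^Q$ with an integer $Q\ge1$. Modulo $2\pi$,
$$\nu\tau_w(x_*)\equiv\sum_{j<k}c_{jk}\sigma_j\sigma_k ,\qquad c_{jk}=\begin{cases}0,&|k-j|<Q,\\-4\pi/b,&|k-j|=Q,\\4\pi(b-1)b^{Q-1-|k-j|},&|k-j|>Q.\end{cases}$$
Thus $\sum_j|c_{jk}|\le\alpha$ for every $k$.

We now use an induction of a type familiar from zero-free regions of partition functions (see [Bar]). Consider
$$Z(\lambda)=\sum_{\sigma\in\{0,1\}^n}\exp\Big(i\sum_k\lambda_k\sigma_k+i\sum_{j<k}c_{jk}\sigma_j\sigma_k\Big),$$
for any real $\lambda$ and any real symmetric $c$ with $|\lambda_k|+\sum_{j\neq k}|c_{jk}|\le\alpha$ for all $k$. We claim that
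$$|Z|\ge(1+e^{-\alpha}\cos\alpha)^n,\qquad|\partial Z/\partial\lambda_k|\le|Z|\quad\text{for all }k.$$

This is trivial for $n=0$. For the inductive step, fix $k$. Let $Z'$ be the sum with the site $k$ removed, and let $\lambda'$ denote the remaining fields. Then
$$Z=Z'(\lambda')+e^{i\lambda_k}Z'(\lambda'+c_{k\cdot}).$$
The induction hypothesis applies along the segment $\lambda'+tc_{k\cdot}$, $0\le t\le1$. Integrating the logarithmic derivative of $Z'$ along it gives $Z=Z'(\lambda')(1+e^\zeta)$ with $|\zeta|\le\alpha$. Also $Z^{-1}\partial Z/\partial\lambda_k=i/(1+e^{-\zeta})$. Both claims follow from $\mathrm{Re}\,e^{\pm\zeta}\ge e^{-\alpha}\cos\alpha>\frac12$.

We have $M^n1(x_*)=b^{-n}Z(0)$. So the spectral radius of $M$ is at least $(1+e^{-\alpha}\cos\alpha)/b$, which exceeds $\rho$. Apply Lemma 4.2(c) and let $Q\to\infty$. ∎

## Appendix B. Topological pressure

Let $\gamma=\gamma_{\rm conj}(V)$. For $w\in\mathcal W_n$ put $\mu(w)=\sup e^{2\mathrm{Re}\,g_w-2n\gamma}$. By (2.1), evaluating at any point instead of taking the supremum changes $\mu(w)$ by a bounded factor. The function $\mu$ is submultiplicative under concatenation.

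By [Bow, Chapter 1], $\mu(w)$ is uniformly comparable to the mass of the cylinder $w$ for the Gibbs measure of $2\,\mathrm{Re}\,g$. This measure is mixing and has no atoms. It follows that
$$\sum_{w\in\mathcal W_n}\mu(w)\le C,\qquad\max_{w\in\mathcal W_n}\mu(w)\le Ce^{-cn},\qquad\sum_{w\in\mathcal W_n\ \rm closed}\mu(w)\ge c,\tag{B.1}$$
the last for large $n$. Indeed, the maximum tends to $0$ because there are no atoms, and it then decays exponentially by submultiplicativity. The last bound follows from mixing.

**Lemma B.1.** *Let $h\le n/2$. Let $p$ be a probability on orbits of length $n$ with $p(o)\le Cn^2\mu(w)$ for every representative $w$ of $o$. Then the $p$-probability that an orbit is not simple, and the $p\otimes p$-probability that two orbits meet, are both at most $C'n^3e^{-ch}$.*

*Proof.* An orbit that is not simple has a representative with $w_{j+k}=w_k$ for $0\le k\le h$, for some $1\le j\le n/2$. The block $(w_j,\dots,w_{j+h})$ is then determined by $(w_0,\dots,w_j)$. Split $w$ at the positions $j$ and $j+h$. By (B.1), the first and last pieces each contribute a bounded sum, and the middle piece contributes at most $Ce^{-ch}$. Summing over $j$ gives the first bound.

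An orbit that meets a given orbit has a representative beginning with one of at most $n$ prescribed $h$-blocks. By (B.1), the words beginning with a prescribed $h$-block have total weight at most $Ce^{-ch}$. This gives the second bound. ∎
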